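\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sm}{\mathbb S^m}
\newcommand{\Hb}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\nH}{\nabla_{\!H}}
\newcommand{\bd}{\overleftarrow{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\mathrm r(G,H)}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}\quad}

\title{\bf Comparison for anisotropic geometric equations on sub-Riemannian Lie groups}
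\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the sub-Riemannian Lie groups on which the Chen--Giga--Goto comparison principle holds. All geometric level set equations satisfy comparison if and only if every Levi form of the horizontal distribution has rank at most two. Thus every smooth anisotropic curvature flow is well posed in the first Heisenberg group, and whenever the horizontal dimension is at most three. In all higher Heisenberg groups, a horizontal mean curvature flow with a smooth mobility has two Lipschitz solutions starting from one smooth, compactly supported function. The proof uses a regularization which commutes with the dynamics, followed by a blow-up at characteristic points. As a byproduct, Perron's method gives continuous solutions even when comparison fails.
\end{abstract}

\section{Introduction}

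The level set method describes a moving hypersurface through a singular parabolic equation. It rests on the comparison principles of Evans and Spruck \cite{ES}, for mean curvature flow, and of Chen, Giga and Goto \cite{CGG}, for the whole class of geometric equations (see \cite{Giga} for a systematic account). The same equations can be written with the horizontal derivatives of a Lie group, and they then occur in models of the visual cortex \cite{CS}. The main examples are
\begin{equation}\label{aniso}
\pa_t u=\psi(\nH u)\Big(\operatorname{div}_H\big(D\phi(\nH u)\big)+c\Big),
\end{equation}
where $\phi$ is a norm and $\psi$ is a mobility. These are the curvature flows of the sub-Finsler perimeters studied in \cite{FMRS,PR}. They are singular at the characteristic points of smooth level sets, where $\nH u$ vanishes but the full gradient does not, and there the Euclidean proof breaks down. We ask on which groups the theorem of Chen, Giga and Goto remains true.

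Earlier comparison results concern the isotropic flow. Capogna and Citti \cite{CC} treat graphs over Carnot groups, and initial data which remain ordered under all vertical translations. Ferrari, Liu and Manfredi \cite{FLM} treat axisymmetric solutions in the Heisenberg group $\Hb^1$. Baspinar and Citti \cite{BC} work in step two and in $SE(2)$, with a different notion of solution which prescribes the sub-Laplacian at characteristic points. For the usual notion, uniqueness in $\Hb^1$ is recorded as open in \cite{KLZZ}. Existence and approximation are studied in \cite{BFF,CNP,DDR}. General geometric equations on groups of step two are considered by De Zan and Soravia \cite{DS}, who reduce the family of test functions at singular points. To our knowledge, neither a comparison theorem nor a counterexample was known for this class on any non-commutative Carnot group.

We answer the question for every connected Lie group. Comparison holds for all geometric equations exactly when the Levi forms have rank at most two. For a Carnot group, this means that no $\Hb^n$ with $n\ge2$ is a Carnot quotient of it. When the condition fails, uniqueness already fails for \eqref{aniso} with $c=0$ and two Euclidean norms $\phi,\psi$.

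Our starting point is the regularization of Ren \cite{Ren} for path dependent PDEs. His backward distance between two paths is unchanged when both are continued by the same increment. For this reason the sup-convolution built on it maps semicontinuous subsolutions to regular ones, and only regular solutions need to be compared. On a group, continuing a path is multiplication on the right, so the backward distance becomes a right-invariant distance. Group convolutions of this kind were introduced earlier by Wang \cite{Wang} for non-singular equations, and are used in \cite{CC}. Here the regularization makes a blow-up at a characteristic contact point compact. The same invariance gives the continuity of Perron's solutions without any comparison principle.

The blow-up leads to a stationary equation on $\R^m$, for which we prove a Liouville theorem. Blow-ups at contact points are familiar from junction problems \cite{FIM,LS}. The new point is that, in rank two, a positive speed forces the characteristic point to be isolated, so that a translation moves the contact away from it. One step of this argument is a quasiconvexity property in the spirit of \cite{BGJ,KLZZ}.

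Sections \ref{s:prel} and \ref{s:def} fix the notation and the notion of solution, and Section \ref{s:main} states the results. Perron's method is carried out in Section \ref{s:perron}. Section \ref{s:comp} reduces comparison to the Liouville theorem, which is proved in Section \ref{s:liou}. Section \ref{s:fail} constructs the counterexample. Two auxiliary lemmas are proved in Section \ref{s:app}.

\section{Preliminary}\label{s:prel}

Let $G$ be a connected Lie group with identity $e$ and Lie algebra $\g$. Let $H\subset\g$ be a subspace with a scalar product, identified with $\R^m$. We do not require $H$ to generate $\g$. We extend the scalar product to $\g$, write $\g=H\oplus V$ orthogonally, and denote by $\bd$ the associated right-invariant Riemannian distance:
\[
\bd(ph,qh)=\bd(p,q)\qquad\text{for all }p,q,h\in G.
\]
The space of symmetric $m\times m$ matrices, with the operator norm, is $\Sm$. For $\xi\ne0$ we set $\Pi_\xi:=I-\xi\otimes\xi/|\xi|^2$.

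For $\eta\in H$, let $X_\eta$ be the corresponding left-invariant vector field. The horizontal gradient and the symmetric horizontal Hessian are defined by
\[
\nH\f\cdot\eta:=X_\eta\f,\qquad \nH^2\f\,\eta\cdot\eta:=X_\eta^2\f .
\]
Both commute with left translations. In the coordinates $Y\mapsto p\exp Y$, the field $X_\eta$ is analytic near $0$, and
\begin{equation}\label{fields}
X_\eta(Y)=\eta+\tfrac12[Y,\eta]+O(|Y|^2).
\end{equation}

\begin{defn}
For $\lambda\in\g^*$ vanishing on $H$, the \emph{Levi form} $J_\lambda$ is the skew-symmetric matrix given by $J_\lambda x\cdot\eta:=\lambda([x,\eta])$ for $x,\eta\in H$. We set
\[
\rk:=\max\{\operatorname{rank}J_\lambda:\ \lambda\in\g^*,\ \lambda|_H=0\}.
\]
\end{defn}

This number is even, so $\rk\le2$ whenever $m\le3$. That covers $\Hb^1$, $SE(2)$, $SU(2)$, and Carnot groups of any step with at most three generators. The number equals $2$ for $\Hb^1\times\R^k$, $4$ for $\Hb^1\times\Hb^1$, and $2n$ for $\Hb^n$.

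A function $f$ on $\R^N$ is \emph{$C$-semiconvex} if $f+\frac C2|x|^2$ is convex, and \emph{$C$-semiconcave} if $-f$ is $C$-semiconvex. By the gradient estimate for convex functions, a $C$-semiconvex $f$ with $|f|\le C|x|^2$ on $\{|x|\le 2R\}$ satisfies
\begin{equation}\label{lip}
|f(x)-f(y)|\le C'R\,|x-y|\qquad\text{for }|x|,|y|\le R,
\end{equation}
where $C'$ depends only on $C$. We use Alexandrov's theorem and Jensen's lemma \cite[Theorem A.2, Lemma A.3]{CIL} in the following form.

\begin{lem}\label{l:jensen}
Let $f_1$ be semiconvex, $f_2$ semiconcave and $\chi$ of class $C^2$ near $x$. Suppose that $f_1-f_2-\chi$ has a local maximum at $x$. Then $f_1,f_2$ are differentiable at $x$. Moreover, they have second order Taylor expansions at some points $x_k\to x$, with
\[
Df_i(x_k)\to Df_i(x),\qquad D^2f_i(x_k)\to A_i,\qquad A_1\le A_2+D^2\chi(x).
\]
\end{lem}

The next lemma is proved in the appendix.

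\begin{lem}\label{l:zeta}
There is a smooth function $\zeta\ge0$ on $G$ with compact sublevel sets such that $C_\zeta:=\sup(|\nH\zeta|+|\nH^2\zeta|)<\infty$.
\end{lem}

\section{Definition of viscosity solution for geometric equations}\label{s:def}

We study the equation
\begin{equation}\label{PDE}
\pa_tu=F(\nH u,\nH^2u).
\end{equation}

\begin{defn}\label{d:geom}
A function $F:(\R^m\setminus\{0\})\times\Sm\to\R$ is a \emph{geometric operator} if:

\noindent(i) $F(\xi,A)$ is non-decreasing in $A$;

\noindent(ii) $F(s\xi,sA)=sF(\xi,A)$ for $s>0$, and $F(\xi,A)=F(\xi,\Pi_\xi A\Pi_\xi)$;

\noindent(iii) the map $(r,\nu,A)\mapsto F(r\nu,A)$ extends to a continuous function on $[0,\infty)\times S^{m-1}\times\Sm$. Its value at $r=0$ is denoted by $F_0(\nu,A)$.
\end{defn}

Equation \eqref{aniso} corresponds to $F=\psi(\xi)\big(\tr(D^2\phi(\xi)A)+c\big)$. This operator is geometric if $\phi$ is convex and $C^2$ off the origin, $\psi\ge0$ is continuous, and both are positively $1$-homogeneous. In general, (ii) and (iii) give a constant $\Lambda$ such that
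\begin{equation}\label{growth}
|F(\xi,A)|\le\Lambda(|\xi|+|A|),\qquad |F_0(\nu,A)|\le\Lambda|A|.
\end{equation}
The semicontinuous envelopes $F^*,F_*$ agree with $F$ for $\xi\ne0$, while
\[
F^*(0,A)=\max_\nu F_0(\nu,A),\qquad F_*(0,A)=\min_\nu F_0(\nu,A).
\]

\begin{defn}[Viscosity solution]
An upper semicontinuous function $u$ is a \emph{subsolution} of \eqref{PDE} if $\pa_t\f\le F^*(\nH\f,\nH^2\f)$ at every local maximum of $u-\f$, for all $\f\in C^2$. A lower semicontinuous function $v$ is a \emph{supersolution} if $\pa_t\f\ge F_*(\nH\f,\nH^2\f)$ at every local minimum of $v-\f$. A \emph{solution} is a function with both properties.
\end{defn}

Subsolutions are preserved by left translations, time shifts and addition of constants. They are also preserved by locally uniform limits, and by upper semicontinuous envelopes of locally bounded suprema \cite[Sections 4 and 6]{CIL}. Replacing $u$ by $-u$ and $F$ by $-F(-\xi,-A)$ exchanges subsolutions and supersolutions.

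\section{Main results}\label{s:main}

\subsection{Comparison result for semicontinuous viscosity solutions}

Sections \ref{s:comp} and \ref{s:liou} establish the following theorem.

\begin{thm}\label{t:comp}
Assume $\rk\le2$, and let $F$ be a geometric operator. Let $O\subset G$ be open and relatively compact. Let $u$ and $-v$ be bounded and upper semicontinuous on $[0,T]\times\ol O$, with $u$ a subsolution and $v$ a supersolution of \eqref{PDE} in $(0,T)\times O$. If $u\le v$ on $(\{0\}\times\ol O)\cup([0,T]\times\pa O)$, then $u\le v$ on $[0,T)\times\ol O$.
\end{thm}

\begin{rem}
At points where $\nH\f=0$, the proof uses only $\pa_t\f\le\Lambda|\nH^2\f|$ for subsolutions and $\pa_t\f\ge-\Lambda|\nH^2\f|$ for supersolutions, with some constant $\Lambda$. It therefore also applies to the definition of \cite{CC}.
\end{rem}

\subsection{Existence via Perron's method}

Let $C_0(G)$ be the space of continuous functions vanishing at infinity. For $u_0\in C_0(G)$, let $\cD(u_0)$ be the set of upper semicontinuous functions $w$ on $[0,\infty)\times G$ which are bounded on each strip $[0,T]\times G$, are subsolutions for $t>0$, and satisfy $w(0,\cdot)\le u_0$. Set
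\[
\ol u:=\sup\{w:\ w\in\cD(u_0)\},
\]
and define $\ul u$ symmetrically as an infimum of supersolutions. The next result, proved in Section \ref{s:perron}, needs no condition on $\rk$.

\begin{thm}\label{t:perron}
Let $F$ be a geometric operator and $u_0\in C_0(G)$. Then $\ol u$ and $\ul u$ are continuous solutions of \eqref{PDE} with initial value $u_0$. They vanish at infinity, uniformly on strips. If $u_0\in C_c^\infty(G)$, they are Lipschitz continuous for the distance $|t-s|+\bd(p,q)$.
\end{thm}

\subsection{Sharpness of the rank condition}

The converse of Theorem \ref{t:comp} is proved in Section \ref{s:fail}.

\begin{thm}\label{t:fail}
Assume $\rk\ge4$. Then there are an invertible matrix $M$ and a function $u_0\in C_c^\infty(G)$ such that the equation
\begin{equation}\label{mob}
\pa_tu=|M\nH u|\,\operatorname{div}_H\Big(\frac{\nH u}{|\nH u|}\Big),
\qquad\text{i.e.}\quad F(\xi,A)=\frac{|M\xi|}{|\xi|}\tr(\Pi_\xi A),
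\end{equation}
satisfies $\ol u(t,e)>\ul u(t,e)$ for all small $t>0$.
\end{thm}

\begin{cor}\label{c:main}
The following statements are equivalent.

\noindent{\rm(i)} $\rk\le2$.

\noindent{\rm(ii)} The conclusion of Theorem \ref{t:comp} holds for every geometric operator.

\noindent{\rm(iii)} For every geometric operator and every $u_0\in C_0(G)$, Equation \eqref{PDE} has exactly one continuous solution which is bounded on strips and has initial value $u_0$.
\end{cor}

\begin{proof}
Theorem \ref{t:comp} gives (i)$\Rightarrow$(ii). Theorems \ref{t:perron} and \ref{t:fail} give (iii)$\Rightarrow$(i). Assume (ii). Since $\ol u$ and $\ul u$ vanish at infinity, we may compare $\ol u-\e$ with $\ul u$ on large sets $O$. Hence $\ol u\le\ul u$. Every solution as in (iii) lies between $\ul u$ and $\ol u$, and (iii) follows.
\end{proof}

\begin{rem}
When $\rk\ge4$, our results do not decide which individual operators satisfy comparison. Crystalline norms, and speeds which grow superlinearly in the curvature, fall outside Definition \ref{d:geom}.
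\end{rem}

\section{Perron's method}\label{s:perron}

We follow Ishii's construction \cite{Ishii}. Continuity will come from invariance instead of comparison.

\begin{lem}\label{l:barrier}
Let $B\in C^2([0,\infty)\times G)$ be bounded below on strips, with $B(0,\cdot)\ge u_0$ and $\pa_tB\ge\Lambda(|\nH B|+|\nH^2B|)$. Then $w\le B$ for all $w\in\cD(u_0)$.
\end{lem}

\begin{proof}
Let $B_\delta:=B+\delta\big(\zeta+\Lambda C_\zeta t+\frac1{T-t}\big)$ on $[0,T)\times G$. If $w>B_\delta$ somewhere, then $w-B_\delta$ attains its maximum at a point with $t>0$. There \eqref{growth} gives
$\pa_tB_\delta\le\Lambda(|\nH B_\delta|+|\nH^2B_\delta|)<\pa_tB_\delta$, which is absurd. We conclude by letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:perron}]
By symmetry we consider only $\ol u$. Since constants may be added to subsolutions, the map $u_0\mapsto\ol u$ is $1$-Lipschitz for the supremum norm. We may therefore assume $u_0\in C_c^\infty(G)$.

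\step{1} Let $C:=\Lambda\sup(|\nH u_0|+|\nH^2u_0|)$. Then $u_0-Ct\in\cD(u_0)$, and Lemma \ref{l:barrier} applies to $u_0+Ct$. Thus $|\ol u-u_0|\le Ct$. The upper semicontinuous envelope of $\ol u$ therefore belongs to $\cD(u_0)$, and so equals $\ol u$. For large $C_1$, the lemma also applies to $B=C_1e^{C_1t-\zeta}$, and $-B\in\cD(u_0)$. This gives the decay at infinity.

\step{2} Let $L$ be the Lipschitz constant of $u_0$ for $\bd$. Since $\bd(gp,p)=\bd(g,e)$, the function $\ol u(t,gp)-L\bd(g,e)$ belongs to $\cD(u_0)$ for every $g\in G$. Hence $\ol u(t,\cdot)$ is $L$-Lipschitz for $\bd$.

For $h>0$ we have $\ol u(t+h,p)-Ch\in\cD(u_0)$, so $\ol u(t+h,\cdot)\le\ol u(t,\cdot)+Ch$. Next define $w:=u_0-Ct$ for $t\le h$, and $w:=\ol u(t-h,\cdot)-Ch$ for $t\ge h$. If $\f$ touches $w$ from above at time $h$, then
\[
\pa_t\f\le-C,\qquad \nH\f=\nH u_0,\qquad \nH^2\f\ge\nH^2u_0
\]
at that point, so the subsolution inequality holds. Hence $w\in\cD(u_0)$, which gives $\ol u(t+h,\cdot)\ge\ol u(t,\cdot)-Ch$.

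\step{3} Suppose that $\f$ touches $\ol u$ from below at a point with $t>0$, and that $\pa_t\f<F_*(\nH\f,\nH^2\f)$ there. We may assume that the contact is strict. The inequality persists on a small closed ball around the point, and $\f+\delta<\ol u$ on the boundary of the ball for small $\delta>0$. Replacing $\ol u$ by $\max(\ol u,\f+\delta)$ in the ball gives a larger element of $\cD(u_0)$. This contradiction shows that $\ol u$ is a supersolution.
\end{proof}

\section{Comparison result}\label{s:comp}

\subsection{Regularization}

Fix a smooth function $\rho\ge0$ on $G$ which equals $\bd(\cdot,e)^2$ near $e$, is positive elsewhere, and equals $1$ outside a compact set. For $u,v$ as in Theorem \ref{t:comp}, and $Q:=[0,T]\times\ol O$, define
\begin{align*}
u^k(t,p)&:=\max_{(s,q)\in Q}\big\{u(s,q)-k|t-s|^2-k\rho(qp^{-1})\big\},\\
v^k(t,p)&:=\min_{(s,q)\in Q}\big\{v(s,q)+k|t-s|^2+k\rho(qp^{-1})\big\}.
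\end{align*}

\begin{lem}\label{l:reg}
The function $u^k$ is locally semiconvex in every chart, and $u^k\downarrow u$ on $Q$. On any open set with compact closure in $(0,T)\times O$, it is a subsolution for large $k$. The symmetric statements hold for $v^k$.
\end{lem}

\begin{proof}
The function $u^k$ is a supremum of functions with locally uniformly bounded second derivatives, hence is locally semiconvex. For $(t,p)\in Q$, a maximizer $(s,q)$ satisfies $|t-s|^2+\rho(qp^{-1})\le2\sup|u|/k$. This and upper semicontinuity give $u^k\downarrow u$. It also shows that, on the given open set, maximizers lie in $(0,T)\times O$ for large $k$.

Let $\f$ touch $u^k$ from above at $(t,p)$, let $(s,q)$ be such a maximizer, and put $g:=qp^{-1}$. For $(s',q')$ near $(s,q)$,
\[
u(s',q')-k|t-s|^2-k\rho(g)\le u^k(s'+t-s,g^{-1}q')\le\f(s'+t-s,g^{-1}q'),
\]
with equality at $(s,q)$. The subsolution inequality for $u$ at $(s,q)$ is, by left invariance, the required inequality for $\f$ at $(t,p)$.
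\end{proof}

\subsection{The tangent equation}

Let $J$ be a skew-symmetric $m\times m$ matrix and $E\in\R$. For $\chi\in C^2(\R^m)$ we write $\xi[\chi](x):=D\chi(x)+\frac12Jx$.

\begin{defn}
A continuous function $K$ on $\R^m$ is an \emph{$E$-subsolution} if, at every local maximum of $K-\chi$ with $\chi\in C^2$,
\[
E\le F_0\big(\xi[\chi]/|\xi[\chi]|,D^2\chi\big)\ \text{ if }\xi[\chi]\ne0,
\qquad E\le\Lambda|D^2\chi|\ \text{ if }\xi[\chi]=0.
\]
We define \emph{$E$-supersolutions} with local minima, reversed inequalities and $-\Lambda$.
\end{defn}

By \eqref{growth}, $E$-subsolutions are stable under locally uniform limits and continuous suprema. They are also preserved by the maps
\begin{equation}\label{sym}
K\mapsto s^{-2}K(s\,\cdot)\quad(s>0),\qquad T_aK(x):=K(x+a)+\tfrac12Ja\cdot x\quad(a\in\R^m).
\end{equation}
Indeed $\xi[T_a\chi](x)=\xi[\chi](x+a)$. The maps $T_a$ are what remains of the left translations after blow-up. The following Liouville theorem is the subject of Section \ref{s:liou}.

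\begin{thm}\label{t:liou}
Assume $\operatorname{rank}J\le2$. Let $K_1$ be a $C$-semiconvex $E_1$-subsolution and $K_2$ a $C$-semiconcave $E_2$-supersolution, with
\[
-C|x|^2\le K_1(x)\le K_2(x)\le C|x|^2\qquad\text{on }\R^m.
\]
Then $E_1\le E_2$.
\end{thm}

\subsection{Comparison result for general geometric operators}

\begin{prop}\label{p:regular}
Assume $\rk\le2$. Near $(\hat t,\hat p)$, let $u$ be a semiconvex subsolution and $v$ a semiconcave supersolution. If $\vartheta\in C^2$ and $u-v-\vartheta(t)$ has a local maximum at $(\hat t,\hat p)$, then $\vartheta'(\hat t)\le0$.
\end{prop}

\begin{proof}
Set $\hat u(t,Y):=u(\hat t+t,\hat p\exp Y)-u(\hat t,\hat p)$, and define $\hat v$ likewise. By Lemma \ref{l:jensen}, both are differentiable at the origin. Their differentials in $Y$ equal the same $\lambda\in\g^*$, and their time derivatives $E_1,E_2$ satisfy $E_1-E_2=\vartheta'(\hat t)$. We must show that $E_1\le E_2$.

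\step{1} Suppose that $\xi:=\lambda|_H\ne0$. We apply the viscosity inequalities at the points given by Lemma \ref{l:jensen} and pass to the limit. At $Y=0$, the horizontal Hessian is the $H$-block of the Euclidean one. We thus obtain matrices $A_1\le A_2$ in $\Sm$ with
$E_1\le F(\xi,A_1)\le F(\xi,A_2)\le E_2$.

\step{2} From now on $\lambda|_H=0$, and $J:=J_\lambda$ has rank at most two. Let
\[
R_1:=\hat u-E_1t-\lambda(Y),\qquad R_2:=\hat v-E_2t-\lambda(Y).
\]
Semiconvexity, semiconcavity and the maximum property give, near the origin,
\[
-C(t^2+|Y|^2)\le R_1\le R_2+Ct^2,\qquad R_2\le C(t^2+|Y|^2).
\]
By \eqref{lip}, $R_i(r^2t,rx+r^2z)=R_i(0,rx)+O(r^3)$ as $r\to0$, locally uniformly in $(t,x,z)\in\R\times H\times V$. By \eqref{lip} again, along a common sequence $r\to0$, the functions $r^{-2}R_i(0,rx)$ converge locally uniformly to functions $K_i$ on $H$. These have the semiconvexity, semiconcavity and bounds required in Theorem \ref{t:liou}. Moreover,
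\[
U_r(t,x,z):=r^{-2}\hat u(r^2t,rx+r^2z)\longrightarrow E_1t+\lambda(z)+K_1(x)
\]
locally uniformly.

\step{3} Let $X^r_\eta$ be the field $rX_\eta$ written in the variables $(x,z)$, and let $\pi_V$ be the projection on $V$. By \eqref{fields},
\[
X_\eta^r\longrightarrow\eta\cdot\pa_x+\tfrac12\pi_V[x,\eta]\cdot\pa_z\qquad\text{in }C^1_{\rm loc}.
\]
Under this scaling, $\pa_t\hat u$, $X_\eta\hat u$ and $X_\eta^2\hat u$ become $\pa_tU_r$, $rX_\eta^rU_r$ and $(X_\eta^r)^2U_r$.

Let $K_1-\chi$ have a local maximum at $x_0$, and put
\[
\Phi:=E_1t+\lambda(z)+\chi(x)+t^2+|z|^4+|x-x_0|^4 .
\]
Then $U_r-\Phi$ has local maxima at points tending to $(0,x_0,0)$. At these points, the gradient $\xi_r$ and the Hessian $A_r$ of $\Phi$ along the fields $X_\eta^r$ satisfy
\[
\xi_r\to\xi[\chi](x_0),\qquad A_r\to D^2\chi(x_0),\qquad E_1+o(1)\le F^*(r\xi_r,A_r).
\]
Definition \ref{d:geom} (iii) and \eqref{growth} now show that $K_1$ is an $E_1$-subsolution. In the same way, $K_2$ is an $E_2$-supersolution. Theorem \ref{t:liou} gives $E_1\le E_2$.
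\end{proof}

\begin{proof}[Proof of Theorem \ref{t:comp}]
Suppose that the conclusion fails. Then, with $\vartheta(t):=\delta/(T-t)$ and $\delta>0$ small, $w:=u-v-\vartheta$ has a positive maximum on $Q$. The upper semicontinuous functions $w^k:=u^k-v^k-\vartheta$ decrease to $w$. Their maximum points therefore accumulate only at maximum points of $w$, which form a compact subset of $(0,T)\times O$. By Lemma \ref{l:reg}, Proposition \ref{p:regular} applies to $u^k$ and $v^k$ for large $k$. This contradicts $\vartheta'>0$.
\end{proof}

\section{Liouville theorem for the tangent equation}\label{s:liou}

In this section we prove Theorem \ref{t:liou}. Let $K_1,K_2$ satisfy its hypotheses, and suppose for contradiction that $E_1>E_2$.

\subsection{Contact points and the kernel of the Levi form}

For $\e>0$ and $a,b\in\R^m$, consider the function
\begin{equation}\label{pen}
x\longmapsto T_aK_1(x)-K_2(x)-\e|x-b|^2 .
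\end{equation}
By \eqref{lip} and $K_1\le K_2$, we have $T_aK_1(x)-K_2(x)\le C''|a|(|x|+|a|)$. Hence \eqref{pen} attains its maximum, and the maximizers are locally bounded in $(\e,a,b)$. The first lemma says that they are almost characteristic.

\begin{lem}\label{l:touch}
There is $\delta\in(0,\frac12)$ with the following property. Let $0<\e\le\delta$, and let $x$ maximize \eqref{pen}. Then $\xi_1:=\xi[K_1](x+a)$ and $\xi_2:=\xi[K_2](x)$ exist, and
\[
\xi_1-\xi_2=2\e(x-b),\qquad \delta|\xi_1|\le2\e|x-b|.
\]
\end{lem}

\begin{proof}
Existence and the identity follow from Lemma \ref{l:jensen}. Suppose that $|\xi_1-\xi_2|<\delta|\xi_1|$. Then both vectors are nonzero, and their directions satisfy $|\nu_1-\nu_2|\le2\delta$. Lemma \ref{l:jensen} gives matrices with
\[
-CI\le A_1\le A_2+2\e I,\quad A_2\le CI,\quad E_1\le F_0(\nu_1,A_1),\quad F_0(\nu_2,A_2)\le E_2 .
\]
Thus $|A_2|\le C+1$ and $0<E_1-E_2\le F_0(\nu_1,A_2+2\delta I)-F_0(\nu_2,A_2)$. For small $\delta$ this contradicts the uniform continuity of $F_0$ on compact sets.
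\end{proof}

\begin{lem}\label{l:kernel}
We have $K_1(x+a)\le K_2(x)$ for all $x\in\R^m$ and $a\in\ker J$.
\end{lem}

\begin{proof}
Fix $s\ge1/\delta$ and $\sigma>0$. For $\theta\in[0,1]$, put $a_\theta:=(1-\theta)a$, $s_\theta:=s+\theta\sigma$ and
\[
\mu(\theta):=\max_x\big\{K_1(x+a_\theta)-K_2(x)-|x|^2/s_\theta\big\}.
\]
The function $\mu$ is continuous and $\mu(1)=0$. Let $x$ be a maximizer at $\theta<1$. Since $Ja=0$, Lemma \ref{l:touch} applies with $b=0$ and $\e=1/s_\theta$, and $DK_1(x+a_\theta)\cdot a=\xi_1\cdot a$. Keeping $x$ fixed as $\theta$ increases, we find
\[
\liminf_{h\downarrow0}\frac{\mu(\theta+h)-\mu(\theta)}h
\ \ge\ \sigma\frac{|x|^2}{s_\theta^2}-\xi_1\cdot a
\ \ge\ \sigma\frac{|x|^2}{s_\theta^2}-\frac{2|a|}{\delta}\frac{|x|}{s_\theta}
\ \ge\ -\frac{|a|^2}{\delta^2\sigma}.
\]
Hence $\mu(0)\le|a|^2/(\delta^2\sigma)$. Letting $\sigma\to\infty$ gives $K_1(x+a)-K_2(x)\le|x|^2/s$ for every $x$. It remains to let $s\to\infty$.
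\end{proof}

\subsection{Convexity in the plane}

In this subsection the dimension is two, and $Jx=j(-x_2,x_1)$ with $j>0$. Fix $\kappa>0$. We call a function $K$ on $\R^2$ \emph{$\kappa$-curved} if it is semiconvex and
\begin{equation}\label{curved}
D^2\chi\,\tau\cdot\tau\ge\kappa
\end{equation}
at every local maximum of $K-\chi$ where $\xi[\chi]\ne0$. Here $\tau$ is a unit vector orthogonal to $\xi[\chi]$. This property is preserved by rotations and by the maps \eqref{sym}. It also passes to finite suprema and locally uniform limits of uniformly semiconvex families.

\begin{lem}\label{l:quasi}
If $K$ is $\kappa$-curved, then $K(sy)\le\max(K(0),K(y))$ for all $y\in\R^2$ and $s\in[0,1]$.
\end{lem}

\begin{proof}
After a rotation, $y=(\ell,0)$ with $\ell>0$. Let $\gamma:=\kappa/(2j)$ and $h>0$. On the interval $I_h:=(he^{-\pi/(2\gamma)},he^{\pi/(2\gamma)})$, define
\[
\alpha(r):=\gamma\log(r/h),\qquad \beta(r):=\int_h^r j\,r'\tan\alpha(r')\,dr'.
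\]
Then $\beta\ge\beta(h)=0$, and $\beta\to+\infty$ at both ends of $I_h$. For $\chi(x):=\beta(x_2)-\frac j2x_1x_2$ we have $\xi[\chi]=jx_2(-1,\tan\alpha)\ne0$, where $\alpha=\alpha(x_2)$. With $\tau=(\sin\alpha,\cos\alpha)$,
\[
D^2\chi\,\tau\cdot\tau=\beta''\cos^2\alpha-j\sin\alpha\cos\alpha=j\gamma<\kappa .
\]
Therefore $K-\chi$ attains its maximum over $[0,\ell]\times I_h$ at a point with $x_1\in\{0,\ell\}$. It follows that
\[
K(s\ell,h)+\tfrac j2s\ell h\le\sup\big\{K(x)+\tfrac j2x_1x_2:\ x_1\in\{0,\ell\},\ x_2\in I_h\big\}.
\]
Letting $h\to0$ proves the claim.
\end{proof}

\begin{lem}\label{l:hom}
A $\kappa$-curved, positively $2$-homogeneous function $K$ is positive away from the origin.
\end{lem}

\begin{proof}
In polar coordinates $K=r^2f(\theta)$, where $f$ is periodic, Lipschitz and semiconvex. Put $q:=2f$ and $p:=f'+j/2$, using the right derivative. For almost every $\theta$, the function $K$ has a second order expansion, and in the polar frame
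\[
\xi[K]=r(q,p),\qquad D^2K=\begin{pmatrix}q&q'/2\\ q'/2&q+p'\end{pmatrix}.
\]
Thus \eqref{curved} reads
\begin{equation}\label{ode}
q+\frac{q(qp'-pq')}{p^2+q^2}\ge\kappa\qquad\text{a.e. on }\{(q,p)\ne0\}.
\end{equation}
If $q\equiv0$, then $p=j/2$ and \eqref{ode} fails. So the open set $\{q\ne0\}$ is nonempty. On this set define $\alpha:=\arctan(p/|q|)$. Then \eqref{ode} becomes
\[
\alpha'\ge\frac{\kappa-q}{|q|}\qquad\text{a.e.}
\]
Since $p$ is non-decreasing up to a linear function, the same holds for $\alpha$ on every compact interval in $\{q\ne0\}$. On such an interval $[\theta_1,\theta_2]$ we therefore have
\[
\pi\ \ge\ \alpha(\theta_2)-\alpha(\theta_1)\ \ge\ \int_{\theta_1}^{\theta_2}\frac{\kappa-q}{|q|}\,d\theta .
\]
If $q$ had a zero, a component of $\{q\ne0\}$ would have an endpoint. As $q$ is Lipschitz, the integral would diverge there. So $q$ has constant sign. If $q<0$, the integral diverges as $\theta_2\to\infty$. Hence $q>0$.
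\end{proof}

\begin{lem}\label{l:pos}
Let $K$ be $\kappa$-curved, with $K(0)=0$ and $K\le C_1|x|^2$. Then $K(y)>0$ for all $y\ne0$.
\end{lem}

\begin{proof}
Suppose that $K(y)\le0$. By Lemma \ref{l:quasi}, $K(sy)\le0$ for $s\in[0,1]$. Semiconvexity gives $K(x)+K(-x)\ge-C_2|x|^2$, so $|K|\le C_3|x|^2$. The functions $\sup_{0<s\le\sigma}s^{-2}K(sx)$ are therefore finite, uniformly semiconvex and $\kappa$-curved. As $\sigma\downarrow0$ they decrease, locally uniformly, to
\[
\widetilde K(x):=\limsup_{s\downarrow0}s^{-2}K(sx).
\]
This function is $\kappa$-curved and $2$-homogeneous, and $\widetilde K(y)\le0$. That contradicts Lemma \ref{l:hom}.
\end{proof}

We can now isolate the characteristic point in a scale invariant way.

\begin{prop}\label{p:isolated}
Let $K$ be $\kappa$-curved, with $|K|\le C|x|^2$, and let $C_1>0$. There is $c>0$ such that $|\xi|\ge c|y|$ whenever $y,\xi\in\R^2$ satisfy
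\begin{equation}\label{above}
T_yK(h)\le K(y)+\xi\cdot h+C_1|h|^2\qquad\text{for all }h\in\R^2.
\end{equation}
\end{prop}

\begin{proof}
Otherwise \eqref{above} holds for pairs $(y_k,\xi_k)$ with $y_k\ne0$ and $|\xi_k|/|y_k|\to0$. Along a subsequence, $y_k/|y_k|$ tends to a unit vector $y$, and $|y_k|^{-2}K(|y_k|\,\cdot)$ tends locally uniformly to a $\kappa$-curved function $K^\infty$. We have
\[
|K^\infty|\le C|x|^2,\qquad K':=T_yK^\infty-K^\infty(y)\le C_1|x|^2,\qquad K'(0)=0 .
\]
Lemma \ref{l:pos} gives both $K^\infty(y)>0$ and $K'(-y)>0$. But $Jy\cdot y=0$, so $K'(-y)=-K^\infty(y)$.
\end{proof}

\subsection{Proof of the Liouville theorem}

\begin{proof}[Proof of Theorem \ref{t:liou}]
Since $E_1>E_2$, either $E_1>0$ or $E_2<0$. The substitution
\[
\big(K_1,K_2,E_1,E_2,J,F_0(\nu,A)\big)\longmapsto\big(-K_2,-K_1,-E_2,-E_1,-J,-F_0(-\nu,-A)\big)
\]
preserves the hypotheses. We may therefore assume $E_1>0$.

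\step{1} By Lemma \ref{l:kernel},
\[
K_1\le\sup_{a\in\ker J}K_1(\cdot+a)\le\inf_{a\in\ker J}K_2(\cdot+a)\le K_2 .
\]
The two middle functions satisfy the hypotheses of the theorem, with the same constants. So we may assume that $K_1$ and $K_2$ are invariant under translations along $\ker J$. If $J=0$, then $K_1\equiv0$, and the test function $\chi=0$ gives $E_1\le0$, a contradiction.

\step{2} Hence $P:=(\ker J)^\perp$ is a plane. In a suitable orthonormal basis of $P$ we have $Jx=j(-x_2,x_1)$ with $j>0$. Choose $\kappa>0$ with $\Lambda\kappa<E_1$.

We claim that $K_1|_P$ is $\kappa$-curved. A test function $\chi$ for $K_1|_P$, extended constantly along $\ker J$, is a test function for $K_1$. If $\xi[\chi]\ne0$ has direction $\nu$, and $\tau\in P$ is a unit vector orthogonal to $\nu$, then
\[
\Pi_\nu D^2\chi\,\Pi_\nu=(D^2\chi\,\tau\cdot\tau)\,\tau\otimes\tau .
\]
By Definition \ref{d:geom} (i), (ii) and \eqref{growth}, we get $E_1\le\Lambda(D^2\chi\,\tau\cdot\tau)^+$. This proves the claim. Let $c$ be the constant of Proposition \ref{p:isolated} for $K_1|_P$ and $C_1=C+1$.

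\step{3} Fix $\e\in(0,\delta]$ with $2\e<c\delta$. For $a\in P$, let $x$ maximize \eqref{pen} with $b=-a$, and put $y:=x+a$. Then $x\in P$, by invariance along $\ker J$. The maximum property and the semiconcavity of $K_2$ give
\[
K_1(y+h)\le K_1(y)+DK_1(y)\cdot h+C_1|h|^2\qquad\text{for all }h\in P.
\]
This is \eqref{above} with $\xi=\xi_1$. Proposition \ref{p:isolated} and Lemma \ref{l:touch} yield
\[
c|y|\le|\xi_1|\le\frac{2\e}\delta|y| .
\]
Therefore $y=0$, and $\xi_2=\xi_1=0$. In other words, $K_2$ is differentiable at $x=-a$, with $DK_2(x)=-\frac12Jx$. Since $a\in P$ is arbitrary, $K_2|_P$ is smooth and its Hessian equals $-\frac12J$. This matrix is not symmetric, and we have reached a contradiction.
\end{proof}

\section{Failure of comparison in higher rank}\label{s:fail}

The mechanism is already visible on polynomials. For $a>0$, set
\[
A^a:=\frac12\begin{pmatrix}a&0\\0&-1/a\end{pmatrix},\qquad
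J^0:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\nu^a:=\frac{(a,1)}{\sqrt{1+a^2}} .
\]
Direct computation shows that $A^a$ is strictly increasing in $a$, and that
\begin{equation}\label{block}
\operatorname{Ran}\big(A^a+\tfrac12J^0\big)=\R\nu^a,\qquad A^a\nu^a\cdot\nu^a=\tr A^a=\tfrac12\big(a-\tfrac1a\big).
\end{equation}

\begin{eg}
Write $\Hb^2=\R^4\times\R$, with $[x,\eta]=(Jx\cdot\eta)\,\pa_z$ and $J=J^0\oplus J^0$. The function
\[
\f_a:=z+\frac a4(x_1^2+x_3^2)-\frac1{4a}(x_2^2+x_4^2)
\]
has its horizontal gradient in the plane $\R\nu^a\oplus\R\nu^a$. At non-characteristic points, $\tr(\Pi_{\nH\f_a}\nH^2\f_a)=\frac12(a-\frac1a)$. Let $M$ act as $2I$ on the plane with $a=2$, and as $I$ on the plane with $a=3$. Then $\f_2+\frac32t$ and $\f_3+\frac43t$ both solve \eqref{mob}. The first lies below the second at $t=0$, and above it on the vertical axis for $t>0$.
\end{eg}

On a general group we need functions whose horizontal normals stay close to a given subspace. The appendix provides them.

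\begin{lem}\label{l:clean}
Let $\lambda|_H=0$, and suppose that $J=J_\lambda\ne0$ has rank $\rk$. For all $A\in\Sm$ and $c\in\R$, there is a smooth function $\f$ near $e$ with the following properties.

\noindent{\rm(i)} For $x\in H$ and $z\in V$,
\[
\f(\exp(x+z))=\lambda(z)+\tfrac12Ax\cdot x-\tfrac12\lambda([z,x])+\tfrac c2|z|^2+O(|x|^3+|z|^3).
\]
\noindent{\rm(ii)} As $p\to e$ with $\nH\f(p)\ne0$, all limit points of $\nH\f(p)/|\nH\f(p)|$ belong to $\operatorname{Ran}(A+\frac12J)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:fail}]
\step{1} Choose $\lambda$ such that $J=J_\lambda$ has rank $2n=\rk\ge4$. In an orthonormal basis of $H$,
\[
J=j_1J^0\oplus\dots\oplus j_nJ^0\oplus0,\qquad j_i>0 .
\]
With the same blocks, define
\[
A_1:=j_1A^{a}\oplus\dots\oplus j_nA^{a}\oplus0\ \big|_{a=2},\qquad
A_2:=j_1A^{a}\oplus\dots\oplus j_nA^{a}\oplus I\ \big|_{a=3}.
\]
Then $A_2-A_1$ is positive definite. By \eqref{block}, the spaces $W_i:=\operatorname{Ran}(A_i+\frac12J)$ are complementary in $H$. A unit vector $\nu\in W_1$ has components $\alpha_i(2,1)/\sqrt5$ in the $n$ blocks, with $\sum\alpha_i^2=1$. Hence
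\[
\tr(\Pi_\nu A_1)=\frac34\sum_{i=1}^nj_i(1-\alpha_i^2)\ \ge\ \frac34(n-1)\min_ij_i=:\kappa_1>0 .
\]
This is where $n\ge2$ is needed. Let $\kappa_2:=\max_{|\nu|=1}\tr(\Pi_\nu A_2)$, and choose numbers $N>0$ and $E_1,E_2$ with $\kappa_2<E_2<E_1<N\kappa_1$. Let $M$ act as $NI$ on $W_1$ and as $I$ on $W_2$. The operator in \eqref{mob} then satisfies
\begin{equation}\label{strict}
F(\nu,A_1)>E_1\ \text{ for unit }\nu\in W_1,\qquad F(\nu,A_2)<E_2\ \text{ for unit }\nu\in W_2 .
\end{equation}

\step{2} Let $\f_1,\f_2$ be given by Lemma \ref{l:clean} for $(A,c)=(A_1,0)$ and $(A_2,1)$. Then $\f_i(e)=0$ and $\nH^2\f_i(e)=A_i$. On a small closed ball $\ol O$ around $e$, we have $\f_1<\f_2$ except at $e$. By Lemma \ref{l:clean} (ii) and \eqref{strict}, after shrinking $O$,
\[
F^*(\nH\f_1,\nH^2\f_1)\ge E_1,\qquad F_*(\nH\f_2,\nH^2\f_2)\le E_2\qquad\text{in }O .
\]
At characteristic points these inequalities follow by taking any unit $\nu\in W_i$ in the formulas for $F^*(0,\cdot)$ and $F_*(0,\cdot)$.

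\step{3} Take $u_0\in C_c^\infty(G)$ equal to $\frac12(\f_1+\f_2)$ on $\ol O$, and choose $C$ such that $u_0-Ct\in\cD(u_0)$. Let $\vartheta$ be a smooth function on $[0,\infty)$ with $\vartheta'\le E_1$, with $\vartheta(t)=E_1t$ for small $t$, and with
\[
\vartheta(t)+Ct<\min_{\pa O}(u_0-\f_1)\qquad\text{for all }t\ge0 .
\]
By Step 2, $\f_1+\vartheta$ is a subsolution in $O$. It lies strictly below $u_0-Ct$ on $\pa O$. The function equal to $\max(\f_1+\vartheta,u_0-Ct)$ in $O$, and to $u_0-Ct$ outside $O$, therefore belongs to $\cD(u_0)$. Thus $\ol u(t,e)\ge E_1t$ for small $t$. The symmetric construction with $\f_2$ gives $\ul u(t,e)\le E_2t$ for small $t$. Since $E_1>E_2$, the theorem follows.
\end{proof}

\section{Appendix}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:zeta}]
Let $d(p)$ be the distance from $e$ to $p$ for a left-invariant Riemannian metric. It has compact sublevel sets, and $|d(ph)-d(p)|\le d(h)$. Take $0\le\varrho\in C_c^\infty(G)$ with integral $1$ for a left Haar measure, and set $\zeta(p):=\int d(ph)\varrho(h)\,dh$. Then $\zeta$ is smooth, $\zeta-d$ is bounded, and
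\[
\zeta(p\exp s\eta)-d(p)=\int\big(d(ph)-d(p)\big)\,\varrho\big(\exp(-s\eta)h\big)\,dh .
\]
Differentiating once and twice at $s=0$ gives bounds independent of $p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:clean}]
Let $\f^0$ be the function in (i) without the remainder. By \eqref{fields},
\begin{equation}\label{lin}
\nH\f^0(\exp(x+z))=(A+\tfrac12J)x+O(|x|^2+|z|^2).
\end{equation}
Put $Z:=\ker(A+\frac12J)\oplus V$. We shall correct $\f^0$ at third order so that its horizontal gradient vanishes on a submanifold tangent to $Z$.

\step{1} Let $X_1,\dots,X_m$ be an orthonormal left-invariant horizontal frame. On $T^*G$ define $h_i(p,\mu):=\mu(X_i(p))$, and let $\Sigma:=\{h_1=\dots=h_m=0\}$. The symplectic orthogonal of $T\Sigma$ is spanned by the Hamiltonian vector fields of the $h_i$, and $\{h_i,h_k\}=\pm\mu([X_i,X_k])$. So the kernel of the symplectic form restricted to $\Sigma$ has the same dimension as the kernel of the corresponding Levi form. As $J_\lambda$ has maximal rank, this dimension is constant near $(e,\lambda)$.

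By Darboux's theorem for closed $2$-forms of constant rank \cite[Section 5.1]{AM}, the restricted form has constant coefficients in suitable local coordinates on $\Sigma$. Consequently, every isotropic subspace of $T_{(e,\lambda)}\Sigma$ is the tangent space of an isotropic submanifold of $\Sigma$.

\step{2} The graph of $d\f^0$ is Lagrangian. By \eqref{lin}, its tangent space at $(e,\lambda)$ meets $T\Sigma$ in an isotropic subspace which projects isomorphically onto $Z$. Step 1 gives an isotropic submanifold of $\Sigma$ with this tangent space. Locally, it is the graph of a section $\mu$ of $T^*G$ over a submanifold $S\ni e$ with $T_eS=Z$. Isotropy means that $\mu|_{TS}$ is closed. Tangency means that $\mu-d\f^0$ vanishes to second order at $e$ along $S$.

Choose coordinates $y=(y',y'')$ centered at $e$ with $S=\{y''=0\}$. Along $S$ we can write
\[
\mu-d\f^0=df(y')+b(y')\cdot dy'',\qquad f=O(|y'|^3),\quad b=O(|y'|^2).
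\]
The function $\f:=\f^0+f(y')+b(y')\cdot y''$ satisfies (i), and $d\f=\mu$ on $S$.

\step{3} Since $\mu$ takes values in $\Sigma$, we have $\nH\f=0$ on $S$. Hence $\nH\f=B(y)y''$ for a smooth matrix function $B$. By (i), formula \eqref{lin} also holds for $\f$. So $B(0)$ is injective, with range $\operatorname{Ran}(A+\frac12J)$. This proves (ii).
\end{proof}

\end{document}
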